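\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\ii}{\mathrm i}
\newcommand{\SYM}{\mathrm{SYM}}

\title{Superlinear Gate Lower Bounds for\\ Depth-Two Circuits with Arbitrary Symmetric Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a polynomial-time computable function of $n$ bits requires
$\Omega(n^{3/2}/\log^{5/2}n)$ gates in depth-two circuits of arbitrary
symmetric gates. It requires $\Omega(n^{5/4}/\log^2n)$ gates when threshold
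gates with arbitrary weights are allowed as well. Both bounds survive the
addition of a majority gate as a third layer. As far as we know, these are the
first superlinear gate lower bounds in either model for a function in
$\mathrm P$; the earlier ones are for a function in $\mathrm{E}^{\mathrm{NP}}$.
We also exhibit an explicit $N\times N$ matrix whose symmetric rank is
$\Omega((\log N/\log\log N)^2)$, nearly the square of the trivial bound.
\end{abstract}

\section{Introduction}\label{sec:introduction}

A \emph{symmetric gate} outputs an arbitrary Boolean function of the number of
its input wires that carry a $1$. A \emph{threshold gate} tests a linear
inequality in its inputs, with arbitrary real weights. A \emph{depth-two
circuit} has a bottom layer of gates, which read input variables, and one
output gate, which reads bottom gates and input variables. Any wire may be
negated, and no gate reads the same variable or gate twice.\footnote{Some limit
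on repeated wires is necessary when gates are counted: a single symmetric gate
with $2^i$ wires from the $i$th variable can compute any function.} If all
gates are symmetric, the circuit is a $\SYM\circ\SYM$ circuit. By the theorem
of Yao and of Beigel and Tarui~\cite{Yao90,BT94}, such circuits of
quasipolynomial size compute every function in $\mathrm{ACC}^0$. This paper
concerns the most basic question about them: does some function in $\mathrm P$
need a superlinear number of gates?

Communication complexity gives an $\Omega(n/\log n)$ gate lower bound, at any
depth~\cite{ROS94}. Much more is known if one of the two layers is restricted.
Inner Product mod~2 needs exponentially many symmetric bottom gates when the
output is a majority gate~\cite{HMPST93} or a threshold
gate~\cite{FKLMSS01}, and there is an $n^{\Omega(\log n)}$ bound for a
symmetric gate over AND gates~\cite{RW93}. For two layers of threshold gates,
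the first superlinear bound was proved by Kane and Williams~\cite{KW16}. They
showed that a function in $\mathrm P$ needs $\Omega(n^{3/2}/\log^3n)$ gates,
even with an extra majority gate on top. Their random restrictions make most
bottom gates constant, which already fails for parity gates.

The superlinear bounds that allow arbitrary symmetric gates in both layers
come from satisfiability algorithms. Tamaki~\cite{Tam16} proved a bound of
$n^2/\log^{O(1)}n$ for depth-two circuits of symmetric and threshold gates;
see~\cite{ACW16,CTW26} for related bounds against threshold circuits. In these
results the hard function is only known to lie in
$\mathrm{E}^{\mathrm{NP}}$, that is, to be computable in time $2^{O(n)}$ with
an $\mathrm{NP}$ oracle.

Our hard function is built from inversion in a finite field. Let $n=3\ell$,
and identify $\F_{2^\ell}$ with $\F_2^\ell$ using an irreducible polynomial of
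degree $\ell$, which can be found in deterministic polynomial
time~\cite{Sho90}. With the convention $0^{-1}=0$, define
\begin{equation}\label{eq:F}
 F_n(x,y)=(-1)^{\,b\cdot(x+a)^{-1}},
 \qquad x\in\F_{2^\ell},\quad y=(a,b)\in\F_{2^\ell}^2,
\end{equation}
where the dot is the inner product on $\F_2^\ell$. This function is computable
in polynomial time. We read the output of a circuit as a sign. We say that
$F_n$ is a \emph{majority vote} of a list of circuits, with repetitions
allowed, if on every input more than half of them agree with $F_n$. Lists of
polynomial length cover all depth-three circuits whose top gate is a threshold
gate with integer weights of polynomially bounded total magnitude.

\begin{theorem}\label{thm:main}
For every $K\ge1$ there is a $c>0$ such that the following holds for all
sufficiently large $n=3\ell$. Suppose that $F_n$ is a majority vote of at most
$n^K$ depth-two circuits of symmetric and threshold gates, and that these
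circuits have $s$ distinct bottom gates in total. Then
\begin{enumerate}
\item[\textup{(a)}] $s\ge c\,n^{3/2}/\log^{5/2}n$ if all bottom gates are
symmetric;
\item[\textup{(b)}] $s\ge c\,n^{5/4}/\log^{2}n$ for any mixture of symmetric
and threshold bottom gates;
\item[\textup{(c)}] $s\ge c\,n^{3/2}/\log^{2}n$ if all bottom gates are
threshold gates.
\end{enumerate}
\end{theorem}

Applied to a single circuit, part~(a) answers the question above, and part~(b)
answers it for the larger class studied by Tamaki. We know of no earlier
superlinear gate lower bound against either class for a function in
$\mathrm P$. Part~(c) is a by-product; it gives the Kane--Williams bound with
one logarithm fewer.

Below the size in part~(a), a depth-two circuit can hardly do better than
guessing.

\begin{theorem}\label{thm:average}
Let $n=3\ell$ be sufficiently large and let $s\ge n$ be an integer. A
depth-two circuit with at most $s$ bottom gates, all symmetric, and with a
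symmetric or threshold output gate agrees with $F_n$ on at most a
$$
 \frac12+n^5\cdot2^{-n/(200(s\log n)^{2/3})}
$$
fraction of the inputs.
\end{theorem}

Our last result concerns matrices. The \emph{symmetric rank} of a Boolean
matrix $M$, in the terminology of Williams~\cite{Wil18}, is the least $r$ such
that
$$
 M[x,y]=\varphi\bigl(\langle u(x),v(y)\rangle\bigr)
$$
for some vectors $u(x),v(y)\in\{0,1\}^r$ and some function
$\varphi:\{0,\ldots,r\}\to\{0,1\}$. In graph theory, this is the intersection
dimension of a bipartite graph, minimized over all
types~\cite{PR94,Juk09}. A lower bound of $2^{(\log\log N)^{\omega(1)}}$ for
an $N\times N$ matrix would place the corresponding function outside
$\mathrm{ACC}^0$, and Williams points out that existing methods do not show
that any explicit matrix has high symmetric rank. Jukna~\cite{Juk09} gives
strong bounds for several special kinds of $\varphi$. For unrestricted
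$\varphi$, the best explicit bound we are aware of is $\Omega(\log N)$, which
holds for every matrix with distinct rows.

\begin{theorem}\label{thm:rank}
For all sufficiently large $n=3\ell$, the matrix
$M[x,y]=(1-F_n(x,y))/2$ has symmetric rank greater than $n^2/(768\log^2n)$.
Repeating its rows gives an explicit $N\times N$ matrix, with $N=4^\ell$, of
symmetric rank $\Omega((\log N/\log\log N)^2)$.
\end{theorem}

This is still far from what an $\mathrm{ACC}^0$ lower bound needs. We note
that the recent lower bounds for the Walsh--Hadamard
matrix~\cite{Alm26,PH26,PP26} are about Inner Product, which is easy in the
models considered here: it has symmetric rank $\log N$, and it is a parity of
$n/2$ AND gates.

\paragraph*{Notation}
Logarithms are to base two, and $\ii^2=-1$. We write
$\langle\cdot,\cdot\rangle$ for the standard inner product on $\R^r$. An
expectation or probability over a finite set refers to the uniform
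distribution. We always assume that $n=3\ell$ is sufficiently large.

\section{The central moment inequality}\label{sec:moment}

Let $X$ be a nonempty finite set. A \emph{feature} is a function
$X\to\{0,1\}$, and a list of $r$ features forms a \emph{feature map}
$u:X\to\{0,1\}^r$. For a nonempty family $\U$ of such maps and a function
$f:X\to\{1,-1\}$, put
$$
 \rho_\U(f):=\max_{u\in\U}\ \sup_{\theta\in\R^r}
 \left|\E_{\xi\in X}\,f(\xi)\,e^{\ii\langle\theta,u(\xi)\rangle}\right|.
$$
All three theorems are deduced from one bound on this quantity.

\begin{lemma}[Few feature sums versus small bias]\label{lem:moment}
Let $k$ and $r$ be positive integers, and let $\U$ be a fixed nonempty family
of maps $X\to\{0,1\}^r$. Let $f:X\to\{1,-1\}$ be a random function, with any
distribution, such that $|\E_f\prod_{\xi\in T}f(\xi)|\le\eta$ for every
$T\subseteq X$ with $1\le|T|\le2k$. Then
\begin{equation}\label{eq:moment}
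 \E_f\,\rho_\U(f)^k
 \le|\U|\left(\sqrt\eta+(k+1)^{r/2}\left(\frac{k}{|X|}\right)^{k/2}\right).
\end{equation}
\end{lemma}

The point is that $r$ may be much larger than $k$. The last term stays small
until $r$ is about $k\log|X|/\log k$, and we will be able to take both $k$ and
$\log|X|$ nearly linear in $n$.

In our application, $X$ is the set of assignments to a block of the
$x$-variables, and $f$ is the restriction of $F_n$ given by a random $y$.
Subsection~\ref{subsec:restrict} chooses the block so that few threshold gates
matter. Subsection~\ref{subsec:features} describes the bottom layer by a small
family of short feature maps. Subsection~\ref{subsec:signal} shows that
correlation with a circuit makes $\rho_\U(f)$ large, and
Subsection~\ref{subsec:bias} uses \eqref{eq:moment} to show that it is
usually small. The two estimates are compared in
Subsection~\ref{subsec:combine}.

The proof of Lemma~\ref{lem:moment} uses a technique from Alman's rigidity
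lower bound for the Walsh--Hadamard matrix~\cite{Alm26}. One groups random
$k$-tuples by a low-dimensional sum and applies Cauchy--Schwarz over the few
possible values of that sum, at the price of raising the correlation to the
$k$th power. Small bias was linked to rigidity earlier by Alon and
Cohen~\cite{AC15}. We give a complete proof of the lemma in
Section~\ref{sec:moment-proof}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main-proof}

Fix a bottom layer with $s_1$ symmetric gates and $s_2$ threshold gates, where
$$
 s:=s_1+s_2\le n^{3/2}.
$$
(For larger $s$ the theorem is trivial. A gate of both kinds may be counted as
either.) Let $\Phi(x,y)\in\{0,1\}^{n+s}$ list the input bits and the values of
the bottom gates.

The argument has two parameters, to be chosen at the end: a real number $D$
and an integer $m$ with
\begin{equation}\label{eq:range}
 D\ge1,\qquad \max\{64D,\,2\log n\}\le m\le\ell.
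\end{equation}
They determine
\begin{equation}\label{eq:params}
 \delta:=2^{-D},\qquad
 \lambda:=2\sqrt D,\qquad
 k:=\left\lfloor\frac{n}{32D}\right\rfloor,\qquad
 h:=\left\lfloor70\lambda s_2\sqrt{m/n}\right\rfloor.
\end{equation}
For independent uniform signs $\chi_i$ and any real vector $w$, Hoeffding's
inequality gives
\begin{equation}\label{eq:hoeffding}
 \Pr\Bigl(\Bigl|\sum_iw_i\chi_i\Bigr|>\lambda\|w\|_2\Bigr)
 \le2e^{-2D}\le\delta.
\end{equation}

\subsection{Restricting to a block of variables}\label{subsec:restrict}

Let $S$ be a set of $m$ of the $x$-variables. We write an input as
$(\xi,z,y)$, where $\xi\in\{0,1\}^S$ and $z$ assigns the remaining
$x$-variables. Encode the input bits as signs $\chi_1,\ldots,\chi_n$. A bottom
threshold gate then tests whether
$$
 Z(\xi)+R(z,y)\ge0,
 \qquad\text{where}\quad
 Z=\sum_{i\in S}w_i\chi_i,\quad R=w_0+\sum_{i\notin S}w_i\chi_i.
$$
Put $\sigma:=(\sum_{i\in S}w_i^2)^{1/2}$. We call the gate \emph{live} at
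$(S,z,y)$ if $\sigma>0$ and $|R(z,y)|\le\lambda\sigma$. By
\eqref{eq:hoeffding}, a gate that is not live equals a constant on all but a
$\delta$ fraction of the points $\xi$. Once $S$ and $z$ are fixed, we call $y$
\emph{good} if at most $h$ of the bottom threshold gates are live at
$(S,z,y)$.

The next lemma is a Littlewood--Offord estimate of a familiar kind;
compare~\cite{Per04,KW16,CSS18}. It is not needed for part~(a), where every
$y$ is good.

\begin{lemma}[Few threshold gates stay live]\label{lem:live}
There are $S$ and $z$ for which at least half of all $y$ are good.
\end{lemma}

\begin{proof}
Take $B:=\lfloor\ell/m\rfloor\ge n/(6m)$ disjoint sets $S_1,\ldots,S_B$, each
containing $m$ of the $x$-variables. Consider one threshold gate on a uniform
input, and let $Z_j,R_j,\sigma_j$ be the quantities above for $S=S_j$. For
this gate, number the sets so that $\sigma_1\ge\cdots\ge\sigma_B$.

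Fix $j$ with $\sigma_j>0$. Call an index $i<j$ \emph{large} if
$|Z_i|\ge\sigma_j/2$, and let $V$ be the number of large indices. We have
$\E Z_i^2=\sigma_i^2\ge\sigma_j^2$ and $\E Z_i^4\le3\sigma_i^4$. By the
Paley--Zygmund inequality, each $i<j$ is therefore large with probability at
least $(3/4)^2/3=3/16$, and these events are independent. A binomial variable
$V'$ with $j-1$ trials and success probability $p$ satisfies
$\E[1/(V'+1)]\le1/(jp)$. Hence
$$
 \E\frac1{\sqrt{V+1}}\le\left(\E\frac1{V+1}\right)^{1/2}
 \le\sqrt{\frac{16}{3j}}.
$$

Condition on all variables outside $S_1\cup\cdots\cup S_{j-1}$, on the values
$|Z_i|$ for $i<j$, and on the values $Z_i$ for those $i<j$ that are not large.
The signs of the $V$ remaining $Z_i$ are independent and uniform. Changing one
of them from negative to positive increases $R_j$ by at least $\sigma_j$. So,
as in Erd\H{o}s's argument~\cite{Erd45}, the sign patterns that put $R_j$ in a
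given half-open interval of length $\sigma_j$ form an antichain. By Sperner's
theorem, their total probability is at most
$$
 2^{-V}\binom{V}{\lfloor V/2\rfloor}\le\frac1{\sqrt{V+1}}.
$$
At most $2\lambda+1\le3\lambda$ such intervals are needed to cover
$[-\lambda\sigma_j,\lambda\sigma_j]$. Thus the gate is live for $S_j$ with
probability at most $3\lambda\sqrt{16/(3j)}\le7\lambda/\sqrt j$. This bound is
trivially true also when $\sigma_j=0$.

Now choose $S$ uniformly among the $B$ sets, and choose $z$ and $y$ uniformly.
Since $\sum_{j\le B}j^{-1/2}\le2\sqrt B$, each gate is live with probability
at most $14\lambda/\sqrt B\le35\lambda\sqrt{m/n}$. For some fixed $S$ and $z$,
the expected number of live gates over $y$ is therefore at most
$35\lambda s_2\sqrt{m/n}$. By Markov's inequality, the number is at most twice
this for at least half of all $y$, and being an integer it is then at most
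$h$.
\end{proof}

Fix such $S$ and $z$, and put
$$
 X:=\{0,1\}^S,\qquad f_y(\xi):=F_n(\xi,z,y)\quad(\xi\in X).
$$

\subsection{The bottom layer has few features}\label{subsec:features}

Symmetric gates need not simplify under the restriction. Instead, we use the
fact that all restrictions of one symmetric gate are close to the span of
about $\sqrt m$ features.

\begin{lemma}[Features of the bottom layer]\label{lem:features}
There is a family $\U$ of maps $X\to\{0,1\}^r$, with
\begin{equation}\label{eq:features}
 r\le m+2\lambda s_1\sqrt m+h,
 \qquad
 |\U|\le\left(\frac{2s_2}{\delta}+1\right)^h,
\end{equation}
that has the following property. For every good $y$, there are $u\in\U$ and an
affine map $\Lambda:\R^r\to\R^{n+s}$ such that
$\Phi(\xi,z,y)=\Lambda(u(\xi))$ for all but an $s\delta$ fraction of
$\xi\in X$.
\end{lemma}

\begin{proof}
Consider a bottom symmetric gate. Let $L(\xi)$ count its wires that come from
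variables in $S$ and carry a $1$. The difference $L-\E L$ is half of a sum of
at most $m$ independent uniform signs. By \eqref{eq:hoeffding}, there is a set
$I$ of at most $\lambda\sqrt m+1\le2\lambda\sqrt m$ integers with
$\Pr(L(\xi)\notin I)\le\delta$. We give the gate the \emph{counting features}
$$
 \xi\mapsto\mathbf 1[L(\xi)=t]\qquad(t\in I).
$$
They do not depend on $y$. For each $y$, the value of the gate is a function
of $L(\xi)$, so it equals a fixed sum of some of its counting features
whenever $L(\xi)\in I$.

Consider next a bottom threshold gate. All its restrictions belong to the
collection of functions $\xi\mapsto\mathbf 1[Z(\xi)\ge\tau]$, $\tau\in\R$,
which is totally ordered pointwise. Classify the members $g$ of this
collection by the integer $\lfloor(\E_\xi g)/\delta\rfloor$, and choose one
\emph{representative} from each class. There are at most
$1/\delta+1\le2/\delta$ classes. Two functions in the same class are pointwise
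comparable and have means within $\delta$, so they differ on at most a
$\delta$ fraction of $X$.

Let $\U$ consist of all feature maps that list, in order, the $m$ bits of
$\xi$, all counting features, and $h$ further features. Each of the last $h$
is either zero or a representative of some threshold gate. Then
\eqref{eq:features} holds.

Given a good $y$, choose $u\in\U$ so that it contains, for each live gate, the
representative of the class of that gate's restriction. Each input bit is a
constant or a coordinate of $u(\xi)$. Outside a $\delta$ fraction of $X$, each
symmetric gate is a sum of coordinates of $u(\xi)$, each live threshold gate
is one coordinate, and each other threshold gate is a constant. These
expressions define $\Lambda$, and a union bound over the $s$ gates completes
the proof.
\end{proof}

\subsection{From the output gate to a single phase}\label{subsec:signal}

We use the standard Fourier expansions of symmetric and threshold gates;
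see~\cite{GKM18} for a use of the latter in pseudorandomness.

\begin{lemma}[Expansion of one gate]\label{lem:fourier}
Let $g:\{0,1\}^d\to\{1,-1\}$, with $2\le d\le n^2$, be computed by one
symmetric or threshold gate. Then there are finitely many $c_t\in\mathbb C$
and $\theta_t\in\R^d$ such that
$$
 g(v)=\sum_tc_t\,e^{\ii\langle\theta_t,v\rangle}\quad(v\in\{0,1\}^d),
 \qquad
 \sum_t|c_t|\le n^3.
$$
For a symmetric gate one can achieve $\sum_t|c_t|\le\sqrt{d+1}$.
\end{lemma}

\begin{proof}
Suppose that $g(v)=\psi(L(v)\bmod q)$, where $L$ is an integer-valued affine
form and $\psi:\mathbb Z/q\mathbb Z\to\{1,-1\}$. Fourier inversion gives
$g(v)=\sum_t\widehat\psi(t)e^{2\pi\ii tL(v)/q}$. The constant term of $L$ only
changes the phases of the coefficients, so it suffices to bound
$\sum_t|\widehat\psi(t)|$.

For a symmetric gate, let $L$ count the wires carrying a $1$, and take
$q=d+1$. Parseval's identity and Cauchy--Schwarz give
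$\sum_t|\widehat\psi(t)|\le\sqrt{d+1}$.

Every threshold function of $d$ bits can be defined with integer weights and
an integer threshold of magnitude $2^{O(d\log d)}$~\cite{MTT61}. Thus there
are an integer affine form $L$ and an integer $Q\le2^{O(d\log d)}$ such that
$|L|<Q$ on $\{0,1\}^d$, and $g(v)=1$ exactly when $L(v)\ge0$. Take $q=2Q$, and
let $\psi$ be $1$ on $0,\ldots,Q-1$ and $-1$ on $-Q,\ldots,-1$. Then
$\widehat\psi(0)=0$, and summing a geometric series gives
$$
 |\widehat\psi(t)|\le\frac1{Q\,|\sin(\pi t/(2Q))|}\le\frac1{|t|}
 \qquad(1\le|t|\le Q).
$$
Hence $\sum_t|\widehat\psi(t)|\le2(1+\ln Q)=O(d\log d)$, which is at most
$n^3$.
\end{proof}

\begin{lemma}[Circuits correlate only through phases]\label{lem:signal}
Let $C$ be a depth-two circuit on our bottom layer, with a symmetric or
threshold output gate, and let $\U$ be the family from
Lemma~\ref{lem:features}. For every good $y$,
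\begin{equation}\label{eq:signal}
 \bigl|\E_{\xi\in X}\,f_y(\xi)\,C(\xi,z,y)\bigr|
 \le n^3\bigl(\rho_\U(f_y)+2s\delta\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Take $u$ and $\Lambda$ from Lemma~\ref{lem:features}, and let
$\theta\in\R^{n+s}$. Since $\Lambda$ is affine,
$e^{\ii\langle\theta,\Lambda(u(\xi))\rangle}$ is a constant of modulus one
times $e^{\ii\langle\theta',u(\xi)\rangle}$, for some $\theta'\in\R^r$. Its
correlation with $f_y$ is therefore at most $\rho_\U(f_y)$ in absolute value.
Replacing $\Lambda(u(\xi))$ by $\Phi(\xi,z,y)$ changes the exponential by at
most $2$, on at most an $s\delta$ fraction of $X$. So
$$
 \bigl|\E_\xi\,f_y(\xi)\,e^{\ii\langle\theta,\Phi(\xi,z,y)\rangle}\bigr|
 \le\rho_\U(f_y)+2s\delta.
$$
The circuit $C$ is one gate applied to $\Phi$, and $n+s\le n^2$. Expanding
this gate by Lemma~\ref{lem:fourier} proves \eqref{eq:signal}.
\end{proof}

\subsection{Small bias of the hard function}\label{subsec:bias}

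The only property of $F_n$ that we need is that, for random $y$, its values
form an almost $2k$-wise independent space in the small-bias sense
of~\cite{NN93,AGHP92}.

\begin{lemma}[Bias of products]\label{lem:bias}
For every nonempty $T\subseteq\F_{2^\ell}$,
$$
 0\le\E_y\prod_{x\in T}F_n(x,y)\le\frac{2|T|}{2^\ell}.
$$
\end{lemma}

\begin{proof}
Averaging \eqref{eq:F} over $b$ shows that the expectation is the probability,
over $a$, that $\sum_{x\in T}(x+a)^{-1}=0$. Let $P(A):=\prod_{x\in T}(A+x)$.
For $a\notin T$, the sum equals $P'(a)/P(a)$. The roots of $P$ are simple, so
$P'$ is a nonzero polynomial, and its degree is less than $|T|$. Hence the sum
vanishes for fewer than $|T|$ values of $a$ outside $T$, and for at most $|T|$
values inside $T$.
\end{proof}

The following proposition does not refer to any circuit.

\begin{proposition}[Moment bound for the restricted function]\label{prop:upper}
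Let $D$ and $m$ satisfy \eqref{eq:range}, and define $\delta$ and $k$ by
\eqref{eq:params}. For any $S$ and $z$ as above, let $\U$ be a nonempty family
of maps $X\to\{0,1\}^r$ with
\begin{equation}\label{eq:budget}
 r\le r_0:=\frac{nm}{256D\log n}
 \qquad\text{and}\qquad
 |\U|\le2^{n/16}.
\end{equation}
Then $\E_y\,\rho_\U(f_y)^k<\delta^k/2$.
\end{proposition}

\begin{proof}
By \eqref{eq:range} we have $n/(32D)\ge6$, so
$$
 \frac n{64D}\le k\le\frac n{32D}
 \qquad\text{and}\qquad km\ge n.
$$
Distinct points $\xi\in X$ give distinct field elements $x=(\xi,z)$. By
Lemma~\ref{lem:bias}, the random function $f_y$ thus satisfies the hypothesis
of Lemma~\ref{lem:moment} with $\eta=4k/2^\ell\le2^{-n/4}$.

Since $k+1\le n\le2^{m/2}$ and $r\log n\le nm/(256D)\le km/4$, we have
$$
 (k+1)^{r/2}\left(\frac k{2^m}\right)^{k/2}
 \le2^{km/8}\cdot2^{-km/4}\le2^{-n/8}.
$$
Lemma~\ref{lem:moment} now gives
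$$
 \E_y\,\rho_\U(f_y)^k\le2^{n/16}\cdot2\cdot2^{-n/8}
 <\tfrac12\,2^{-n/32}\le\tfrac12\,\delta^k,
$$
where the last step uses $kD\le n/32$.
\end{proof}

\subsection{Comparing the two estimates}\label{subsec:combine}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $F_n$ is a majority vote of circuits $C_1,\ldots,C_t$ on our
bottom layer, where $t\le n^K$. Set
$$
 D:=(K+6)\log n,\qquad\text{so that}\qquad\delta=n^{-K-6},
$$
and let $m$ be any integer with $64D\le m\le\ell$. Then \eqref{eq:range}
holds. Take $S,z$ from Lemma~\ref{lem:live} and $\U$ from
Lemma~\ref{lem:features}.

We remove the majority vote by the discriminator argument of~\cite{HMPST93}.
On every input, $\sum_jF_nC_j\ge1$. So for each $y$ there is a $j$ with
$\E_\xi f_y(\xi)C_j(\xi,z,y)\ge n^{-K}$. If $y$ is good, then
Lemma~\ref{lem:signal} gives
$$
 \rho_\U(f_y)\ge n^{-K-3}-2s\delta\ge\delta.
$$
At least half of all $y$ are good, so $\E_y\rho_\U(f_y)^k\ge\delta^k/2$. By
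Proposition~\ref{prop:upper}, one of the two conditions in \eqref{eq:budget}
must fail.

Suppose first that $h\le n/(32D)$. Since $2s_2/\delta+1\le\delta^{-2}$, we get
$|\U|\le2^{2Dh}\le2^{n/16}$, and therefore $r>r_0$. From $m\ge64D$ we have
$r_0\ge n/(4\log n)\ge4h$, and for large $n$ we also have $r_0\ge4m$. The
bound on $r$ in \eqref{eq:features} then forces $2\lambda s_1\sqrt m\ge r_0/2$.
If instead $h>n/(32D)$, then $70\lambda s_2\sqrt{m/n}>n/(32D)$. Substituting
$\lambda=2\sqrt D$ in the two cases, we conclude that for every integer $m$
between $64D$ and $\ell$,
\begin{equation}\label{eq:tradeoff}
 s_1\ge\frac{n\sqrt m}{2048\,D^{3/2}\log n}
 \qquad\text{or}\qquad
 s_2\ge\frac{n^{3/2}}{4480\,D^{3/2}\sqrt m}.
\end{equation}

It remains to choose $m$; the implied constants below depend only on $K$. For
part~(a), we have $s_2=0$, so the first alternative holds, and $m=\ell$ gives
$s=\Omega(n^{3/2}/\log^{5/2}n)$. For part~(b), take
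$m=\lceil\sqrt n\log n\rceil$, which makes both right sides in
\eqref{eq:tradeoff} of order $n^{5/4}/\log^2n$. For part~(c), we have $s_1=0$,
so the second alternative holds, and $m=\lceil64D\rceil$ gives
$s=\Omega(n^{3/2}/\log^2n)$.
\end{proof}

\paragraph{Comparison with earlier gate lower bounds.}
Kane and Williams~\cite{KW16} also combine a small-bias hard function with
restrictions and the Littlewood--Offord lemma. They leave $O(\log n)$
variables free and count the circuits that can remain. This comparison is
useful only while the restricted circuit can be described in fewer than about
$n$ bits, so almost all gates of a superlinear circuit have to disappear. Here
no symmetric gate has to disappear. We count sums of $k$ feature vectors
instead of circuits, and with $m$ free variables this tolerates
$nm/\log^{O(1)}n$ features. A symmetric gate contributes only
$O(\sqrt{m\log n})$ of them, which explains the factor $\sqrt m$ gained in
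\eqref{eq:tradeoff}. Symmetric gates thus favor large blocks and threshold
gates favor small ones; the exponent $5/4$ comes from balancing the two.

\section{Proofs of Theorems~\ref{thm:average} and~\ref{thm:rank}}
\label{sec:consequences}

In both proofs we take $m=\ell$. Thus $S$ contains all the $x$-variables,
$f_y=F_n(\cdot,y)$, and
$$
 r_0=\frac{n^2}{768D\log n}.
$$

\begin{proof}[Proof of Theorem~\ref{thm:average}]
Put $D:=n/(200(s\log n)^{2/3})$. If $D<1$, the claim is trivial. Otherwise
$s\le n^{3/2}$, and \eqref{eq:range} holds because $D\le n^{1/3}$. Let $C$ be
the circuit. After adding unused gates, we may assume that $s_1=s$ and
$s_2=0$. Then $h=0$, every $y$ is good, and the family $\U$ of
Lemma~\ref{lem:features} has a single member. Since $s\ge n$ and
$200^{3/2}>3\cdot768$, its number of features satisfies
$$
 r\le\ell+4s\sqrt{D\ell}\le3s\sqrt{Dn}\le r_0.
$$
Proposition~\ref{prop:upper} and Jensen's inequality give
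$\E_y\rho_\U(f_y)\le\delta$. Averaging \eqref{eq:signal} over $y$, we obtain
$$
 |\E_{x,y}F_n(x,y)C(x,y)|\le n^3(1+2s)\delta\le n^52^{-D}.
$$
The fraction of inputs on which $C$ and $F_n$ agree is $(1+\E F_nC)/2$, so the
theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Put $D:=\log n$, so that $\delta=1/n$ and $r_0=n^2/(768\log^2n)$. Suppose that
$M[x,y]=\varphi(\langle u(x),v(y)\rangle)$ with vectors in $\{0,1\}^r$, where
$r\le r_0$. Appending zero coordinates if necessary, assume $r\ge2$. Let
$\U=\{u\}$.

For each $y$, the function $f_y$ is a symmetric gate applied to those
coordinates of $u(x)$ at which $v(y)$ is $1$. Expanding one of the two factors
in $f_y^2$ by Lemma~\ref{lem:fourier} gives
$$
 1=\E_xf_y(x)^2\le\sqrt{r+1}\;\rho_\U(f_y)\le n\,\rho_\U(f_y).
$$
Hence $\rho_\U(f_y)\ge\delta$ for every $y$, contradicting
Proposition~\ref{prop:upper}. Repeating rows does not change the symmetric
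rank, and $\log N=2n/3$, which gives the last assertion.
\end{proof}

\section{Proof of Lemma~\ref{lem:moment}}\label{sec:moment-proof}

\begin{proof}
Since $\rho_\U(f)^k\le\sum_{u\in\U}\rho_{\{u\}}(f)^k$, we may assume that
$\U=\{u\}$. For $v\in\{0,\ldots,k\}^r$, let $\Omega_v$ be the set of tuples
$(\xi_1,\ldots,\xi_k)\in X^k$ with $u(\xi_1)+\cdots+u(\xi_k)=v$. These
$(k+1)^r$ sets partition $X^k$. Put
$$
 p_v:=\frac{|\Omega_v|}{|X|^k},
 \qquad
 A_v(f):=\frac1{|X|^k}\sum_{(\xi_1,\ldots,\xi_k)\in\Omega_v}\
 \prod_{j=1}^kf(\xi_j).
$$
For every $\theta\in\R^r$, expanding the $k$th power gives
$$
 \left(\E_\xi\,f(\xi)\,e^{\ii\langle\theta,u(\xi)\rangle}\right)^k
 =\sum_ve^{\ii\langle\theta,v\rangle}A_v(f).
$$
The numbers $A_v(f)$ do not depend on $\theta$, so
\begin{equation}\label{eq:fibers}
 \rho_\U(f)^k\le\sum_v|A_v(f)|.
\end{equation}

For $\alpha,\beta\in X^k$, let $T(\alpha,\beta)$ be the set of points that
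occur an odd number of times among the $2k$ entries of $\alpha$ and $\beta$.
The product of $f$ over these entries is $\prod_{\xi\in T(\alpha,\beta)}f(\xi)$.
Its expectation is $1$ if $T(\alpha,\beta)$ is empty, and at most $\eta$
otherwise. Therefore
$$
 \E_fA_v(f)^2\le\eta\,p_v^2+q_v,
 \qquad\text{where}\quad
 q_v:=\Pr_{\alpha,\beta\in X^k}
 \bigl(\alpha,\beta\in\Omega_v\text{ and }T(\alpha,\beta)=\varnothing\bigr),
$$
and so $\E_f|A_v(f)|\le\sqrt\eta\,p_v+\sqrt{q_v}$.

If $T(\alpha,\beta)$ is empty, the $2k$ positions can be split into $k$ pairs
with equal entries. A fixed pairing has this property with probability
$|X|^{-k}$. The number of pairings is $1\cdot3\cdots(2k-1)$, which is at most
$k^k$ by the inequality of arithmetic and geometric means. The events defining
the $q_v$ are disjoint, so $\sum_vq_v\le(k/|X|)^k$.

Finally, take expectations in \eqref{eq:fibers}, use $\sum_vp_v=1$, and apply
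Cauchy--Schwarz over the $(k+1)^r$ values of $v$:
\[
 \E_f\,\rho_\U(f)^k
 \le\sqrt\eta+\sum_v\sqrt{q_v}
 \le\sqrt\eta+(k+1)^{r/2}\left(\frac k{|X|}\right)^{k/2}.\qedhere
\]
\end{proof}

\end{document}
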